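# Two generators suffice for non-uniform lattices of higher rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finite-index subgroup of an irreducible non-uniform lattice of higher rank contains a two-generator subgroup of finite index. The previous general bound was three generators (Sharma–Venkataramana), and two were known to suffice for SLₙ(ℤ) (Meiri).

## 1. Introduction

Lubotzky [Lu] asked whether every finite-index subgroup of SLₙ(ℤ), n ≥ 3, contains a two-generator subgroup of finite index. The question makes sense for every lattice of higher rank. The best previous results that I know are the following.

- Sharma and Venkataramana [ShV] proved that three generators suffice for every non-uniform lattice of higher rank. Their preprint suggests that three might be sharp.
- Long and Reid [LR] found two-generator finite-index subgroups of SL₃(ℤ) with trivial intersection.
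- Meiri [Me] answered Lubotzky's question positively for SLₙ(ℤ).

We settle the question for all non-uniform lattices.

**Theorem.** *Let Γ be an irreducible non-uniform lattice in a connected semisimple Lie group with finite centre, no compact factors, and real rank at least 2. Then there are g, a ∈ Γ such that ⟨g, aᵏ⟩ has finite index in Γ for every k ≥ 1.*

A finite-index subgroup of Γ is again such a lattice. Hence every finite-index subgroup of Γ contains a two-generator subgroup of finite index. The number two is clearly optimal. Cocompact lattices are not treated here.

The idea comes from Singh's paper [Si], which builds on [SiV]. There, two-generator hypergeometric subgroups of Sp₄(ℤ) are shown to be arithmetic in three steps. One finds several conjugates of one generator in a common parabolic subgroup, forms words in them that lie in the unipotent radical, and applies Tits' theorem on unipotent generators. In [Si] the generators are given. We instead construct generators, inside an arbitrary finite-index subgroup, for which this procedure succeeds.

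## 2. Notation and standard facts

By Margulis' arithmeticity theorem, we may assume that Γ is an arithmetic subgroup of G(ℚ). Here G = R_{K/ℚ}𝒢, and 𝒢 is absolutely almost simple and isotropic over a number field K. We may change G by an isogeny and conjugate Γ by G(ℚ). Except in §7, G is simply connected. Lie algebras are over ℚ unless indicated. See [PR] for standard facts on arithmetic groups.

Let S be a maximal ℚ-split torus, M its centralizer, Φ the relative root system, and β the highest root. A nonzero rational X ∈ 𝔤_ψ lies in an 𝔰𝔩₂-triple (X, ψ^∨, X′) with X′ ∈ 𝔤_{−ψ}. The element w_X = exp(−X)exp(X′)exp(−X) induces the reflection in ψ.

The cocharacter λ = β^∨ gives a grading 𝔤 = 𝔤₋₂ ⊕ … ⊕ 𝔤₂ with 𝔤₂ = 𝔤_β. Let P = LU be the corresponding parabolic subgroup, so 𝔲 = 𝔤₁ ⊕ 𝔤₂. Put

Z = exp 𝔤₂, Z⁻ = exp 𝔤₋₂, G_β = ⟨Z, Z⁻⟩.

Fix w = w_X with X ∈ 𝔤₂. An element of the open cell Ω = UwLU is uniquely γ = u(γ)n(γ)u′(γ), with u(γ), u′(γ) ∈ U and n(γ) ∈ wL.

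Let Λ ≤ Γ. A connected ℚ-subgroup H is **full** if Λ ∩ H has finite index in Γ ∩ H. A nilpotent X ∈ 𝔤 is **available** if exp(lX) ∈ Λ for some l ≥ 1.

By Malcev's theory, the available elements in the Lie algebra of a unipotent ℚ-group form a subalgebra, and the corresponding subgroup is full. For U, denote these by 𝔳 and U_Λ. Let 𝔳₁ be the image of 𝔳 in 𝔲/𝔤₂ = 𝔤₁. All three are stable under Λ ∩ P. If 𝔳₁ = 𝔤₁ ≠ 0, then U is full.

**Theorem A** (Tits, Vaserstein, Raghunathan, Venkataramana; see [Ve2, Theorem 1]). *Let H be ℚ-simple of real rank at least 2. If the unipotent radicals of two opposite proper parabolic ℚ-subgroups of H are full, then H is full.*

## 3. Groups of ℚ-rank at least two

Let α be a simple root not orthogonal to β, and put ψ = β − α.

- If Φ has type C_r or BC_r (including B₂ = C₂), then β = 2e₁ and α = e₁ − e₂. Put φ = 2e₂.
- Otherwise α and β generate a subsystem of type A₂. Put φ = −α.

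Choose n₀ ∈ N_G(S)(ℚ) inducing the rotation of the plane ⟨α, β⟩ with φ ↦ β and ψ ↦ α. For g = pn₀ with p ∈ P we have

Ad(g)𝔤_φ = 𝔤_β and Ad(g)𝔤_ψ ⊂ 𝔲.

**Lemma 3.1.** *The elements p ∈ P(ℚ) with the following two properties are Zariski dense in P: g = pn₀ lies in a P(ℚ)-conjugate of Γ, and the spaces Ad(g)ʲ𝔤_β (j ≥ 0) generate 𝔤.*

*Proof.* The closure 𝒳 of Pn₀P is the closure of a relative Bruhat cell. No proper parabolic subgroup contains both P and n₀. Indeed, P is maximal unless Φ has type A_r, and in that case n₀ is a 3-cycle moving both 1 and r+1. So a reduced word s_{δ₁}⋯s_{δ_l} for this cell involves every simple root.

Let Pᵢ be generated by the positive root groups and the root group of −δᵢ. Then 𝒳 = P₁⋯P_l M. The group M normalizes each Pᵢ and is generated by the groups M ∩ Pᵢ. Hence 𝒳 = P₁⋯P_l. Since Γ ∩ Pᵢ is Zariski dense in Pᵢ, the set Γ ∩ 𝒳 is Zariski dense in 𝒳.

Consider the map (p, p′) ↦ p′pn₀p′⁻¹ onto Pn₀P. By the relative Bruhat decomposition, each rational fibre has a rational point. The fibres are homogeneous under the connected group P ∩ n₀Pn₀⁻¹, so rational points are dense in them. Thus the first property holds on a dense set.

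The second property is Zariski open, so it suffices to verify it at one point of 𝒳(ℂ). Choose absolute roots compatibly with Φ, and let f be the sum of the negative Chevalley generators. Choose h in the Cartan subalgebra so that the roots take distinct real values on h, negative for positive roots. There is a curve g(ε) in 𝒳 through 1 with tangent vector h + f. Since (Ad g(ε) − 1)/ε → ad(h+f), it suffices to show that the spaces ad(h+f)ʲ𝔤_β generate 𝔤_ℂ.

Each simple factor has a weight basis in which the negative Chevalley generators act by nonnegative matrices (Lusztig; see [Ge]). For a root ν, let ℓ_ν be the left eigenvector of ad(h+f) with eigenvalue ν(h), normalized to be 1 on the basis vector of weight ν. On basis vectors b of weight greater than ν it is determined by

(ν − wt b)(h) · ℓ_ν(b) = ℓ_ν([f, b]).

All coefficients in this recursion are nonnegative. So ℓ_ν is positive on the highest root vector of its factor, and that vector lies in 𝔤_β ⊗ ℂ. Hence the spaces ad(h+f)ʲ𝔤_β span a space containing every root space of the regular semisimple element h + f. These root spaces generate 𝔤_ℂ. ∎

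**Lemma 3.2.** *For rational p in a nonempty Zariski-open subset of P there is a nilpotent X ∈ 𝔤 with the following property. If g = pn₀ ∈ Λ and X is available, then 𝔤_ψ and 𝔤_β are available.*

*Proof in types C and BC.* Here 𝔤_φ + 𝔲 is nilpotent and [𝔤_φ, 𝔲] ⊂ 𝔤_ψ. Fix 0 ≠ Y ∈ 𝔤_φ and put Θ = ad(Y)∘Ad(g) ∈ End(𝔤_ψ).

We claim that Θ has distinct nonzero eigenvalues for generic p. For p ∈ M(ℂ) we have Θ = ±Ad(θ), where θ = w_Y p n₀ fixes ψ and runs through a coset of M. Choose θ to normalize a Borel subgroup of M and a maximal torus T in it. Then θ also preserves a Borel subgroup containing T in the reductive group with Lie algebra 𝔪 + 𝔤_ψ + 𝔤_{−ψ}. Distinct θ-orbits of its roots therefore have distinct restrictions to (T^θ)° [St, §11]. On the root spaces of one orbit, θ acts as a weighted cyclic permutation. So θt has distinct eigenvalues on 𝔤_ψ for generic t ∈ (T^θ)°, which proves the claim.

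For generic (p, X₁) ∈ P × 𝔤_ψ, the vector X₁ is thus cyclic for Θ. Put X₃ = Ad(g)X₁. The map (ad X₃)²: 𝔤_φ → 𝔤_β is generically bijective, since 𝔰𝔩₂-theory shows this when p = 1. Choose X₀ ∈ 𝔤_φ with (ad X₃)²X₀ = Ad(g)Y, and put X = X₀ + X₁.

The element X̃ = Ad(g)X ∈ X₃ + 𝔤_β is available. So is [[X, X̃], X̃] = Ad(g)Y, and hence so is Y. It follows that [Y, X̃] = ΘX₁ is available and that Θ preserves availability. Thus 𝔤_ψ is available. So is 𝔤_β = [𝔤_ψ, X₃].

*Proof in the other types.* We use the coordinatization of A₂-graded Lie algebras [BM]. The six root spaces are copies e_{ij}(D) of a unital alternative ℚ-algebra D, with

[e_{ij}(x), e_{jl}(y)] = e_{il}(xy).

Inner derivations of D are induced by elements of 𝔪. Index the roots so that φ, ψ, β, α are 12, 13, 23, 21, and take n₀ to be the cyclic permutation.

By 𝔰𝔩₂-theory, D is a division algebra. So D_ℂ is a product of matrix algebras or of octonion algebras, and all its derivations are inner. For a generic derivation δ, the nonzero eigenvalues are simple and the kernel is a product of copies of ℂ. Consequently, for generic η ∈ D_ℂ, the only δ-stable unital subalgebra containing η is D_ℂ.

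The following two operations preserve availability:

(b, b′) ↦ [Ad(g)b, b′] ∈ 𝔤_β for b, b′ ∈ 𝔤_ψ,

(z, z′) ↦ [Ad(g)⁻¹z, z′] ∈ 𝔤_ψ for z, z′ ∈ 𝔤_β.

That they generate both spaces from a single X ∈ 𝔤_ψ is an open condition on (p, X). We verify it over ℂ((ε)), for g = n₀σ with σ = exp(εδ), and X = e₁₃(x) with x = 1 + εη. The operations become σ(b)b′ and σ⁻¹(z)z′.

Intersect the two generated spaces with D_ℂ[[ε]] and reduce modulo ε. Both reductions contain 1, and products from each lie in the other. So they equal one subalgebra B. Put y = σ(x)x. For b ≡ b₀ (mod ε) in the first space, we have modulo ε²

σ⁻¹(y)y − x ≡ 3εη,

σ⁻¹(y)(σ(b)x) − b ≡ ε(2ηb₀ + δb₀ + b₀η).

Thus B contains η and is δ-stable, so B = D_ℂ. ∎

*Proof of the Theorem in ℚ-rank at least two.* Choose g and X by these two lemmas, and scale X so that a = exp X ∈ Γ. Then Λ = ⟨g, aᵏ⟩ is Zariski dense. We finish with a variant of Venkataramana's criterion [Ve1].

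Let 𝔢 ⊂ 𝔳₁ be an L(ℚ)-conjugate of 𝔤_ψ or 𝔤_α, and let γ = unu′ ∈ Λ ∩ Ω. Both 𝔢 + 𝔤₂ and 𝔤₋₂ are available for u⁻¹Λu. The spaces 𝔢 and 𝔤₋₂ lie in the Lie algebra of one unipotent group. So Ad(w)𝔢 ⊂ [𝔤₋₂, 𝔢] is also available for u⁻¹Λu. Conjugating by γ⁻¹u gives Ad(n⁻¹w)𝔢 ⊂ 𝔳₁.

The elements n⁻¹w are Zariski dense in L, so 𝔳₁ contains the L-module generated by 𝔢. Apply this to 𝔤_ψ and to the image of Ad(g)𝔤_ψ = Ad(p)𝔤_α. Since 𝔤_ψ and 𝔤_α generate 𝔤₁ as an L-module, U is full. A conjugate of U under Λ is opposite to U, so Theorem A applies. ∎

## 4. Tools for ℚ-rank one

From now on G has ℚ-rank one. Then L = M and G(ℚ) = P(ℚ) ⊔ Ω(ℚ). We use two simple facts.

**(F1)** Let H ⊃ λ(𝔾_m) be ℚ-simple of real rank at least 2. If U ∩ H is full and Λ ∩ H ⊄ P, then H is full. This follows from Theorem A.

**(F2)** Let a ∈ Λ ∩ M and γ ∈ Λ ∩ Ω, with u = u(γ) ∈ U_Λ. Then 𝔳₁ is stable under n(γ)⁻¹aˡn(γ) for some l ≥ 1.

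To see (F2), note that Λ has finite index in Γ after intersecting both with U_Λ⟨a⟩. So uaˡu⁻¹ ∈ Λ for some l. Now conjugate by γ⁻¹.

Our generator g will never lie in P. By (F1), it therefore suffices to prove that U is full. The following lemma produces the first unipotent elements from two conjugates of a.

**Lemma 4.1.** *Let T ⊂ M be a ℚ-torus with T ∩ Γ Zariski dense in T and with no zero weight on 𝔤₁. Let g = uc ∈ Γ, where u ∈ U(ℚ) and c normalizes T. Then there is a ∈ T ∩ Γ such that, for every Λ = ⟨g, aᵏ⟩:*

1. *𝔳 is T-stable;*
2. *𝔳_ℂ contains every component of log u of nonzero T-weight;*
3. *no nontrivial weight of T on 𝔲, and no nontrivial ratio of weights, takes a root of unity as its value at a.*

*Proof.* A finitely generated abelian group is not a finite union of subgroups of infinite index. So we can choose a such that (3) holds for both a and b = cac⁻¹. This persists under powers, so we may take k = 1. Then (1) follows because 𝔳 is a-stable.

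The commutator of a and gag⁻¹ = ubu⁻¹ lies in Λ ∩ U. Its image in 𝔤₁ is (a−1)(1−b)u₁, where u₁ is the image of u. Hence u₁ ∈ 𝔳₁, and u = vz with v ∈ U_Λ(ℚ) and z ∈ Z(ℚ). Modulo U_Λ, the same commutator is exp((a−1)(1−b) log z). So the components of log z of nonzero weight lie in 𝔳_ℂ. Since log u = log v + log z, this proves (2). ∎

**Lemma 4.2.** *There is g ∈ Γ ∩ Ω satisfying all of the following:*

- *(a) every subgroup of Γ containing g and a nontrivial element of Z is Zariski dense;*
- *(b) any given nonempty Zariski-open condition;*
- *(c) for finitely many sufficiently large primes p, any given nonempty open conditions on n(g) ∈ wM(ℤ_p);*
- *(d) any given λ(ℝ_{>0})-invariant open condition on n(g) ∈ wM(ℝ) that holds somewhere on each component.*

*Proof.* We first show that (a) follows from a condition of type (b). Call g ∈ G(ℂ) *bad* if there is an 𝔰𝔩₂-triple, with middle element P-conjugate to β^∨, whose conjugates under the powers of g fail to generate 𝔤_ℂ. The bad set is constructible.

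Suppose it is dense. Then it contains xtx⁻¹ for a dense set of x, where t generates a Zariski-dense subgroup of a maximal torus. So for a dense set of conjugates of P, a corresponding triple lies in one of the finitely many proper subalgebras 𝔥 containing the Lie algebra of this torus. The G-conjugates of β^∨ in 𝔥 form finitely many orbits under the corresponding group H. Hence, for some 𝔥 and some such triple (X, h, Y) in 𝔥, the parabolic P_h has a dense H-orbit. That is, 𝔥 + 𝔭_h = 𝔤_ℂ. Since h ∈ 𝔥, the algebra 𝔥 contains the negative eigenspaces of h. Since it contains the triple, it also contains the positive ones. So 𝔥 = 𝔤_ℂ, a contradiction.

Now let g ∈ Γ ∩ Ω be not bad. Let H be the Zariski closure of a subgroup containing g and exp X, where 0 ≠ X ∈ 𝔤₂. If H had a nontrivial unipotent radical, it would lie in a proper parabolic ℚ-subgroup. The only one containing exp X is P, and g ∉ P. So H° is reductive and its Lie algebra contains a triple through X. All such triples are P-conjugate, so H = G.

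By strong approximation, (a), (b) and (c) hold on a coset Γ′g₀ of a finite-index subgroup. It remains to arrange (d). For generic v ∈ U define n⁻(v) ∈ wM by v ∈ U⁻n⁻(v)U⁻. For y ∈ U⁻ and x ∈ U we have

n(yxγ) = n(y) · n⁻(u′(y) x u(γ)) · n(γ).  (4.1)

The λ(ℝ_{>0})-conjugates of a translate of a lattice in U^±(ℝ) are dense. Such conjugation changes n and n⁻ only by elements of λ(ℝ_{>0}). So the closure of λ(ℝ_{>0})n(Γ′g₀) is stable under left multiplication by all real elements n(y)n⁻(v).

These elements form a symmetric set containing 1. Let M₁ be the algebraic group they generate. By (4.1), the Zariski closure of UM₁n(g₀)U is stable under U and U⁻, so M₁ = M. The real elements therefore generate a group containing M(ℝ)°. This gives (d). ∎

After conjugating g and Γ by u′(g), we have **g = un**. In (b) we may impose any nonempty open condition on (u, n). We write log u = u₁ + u₂ with uᵢ ∈ 𝔤ᵢ.

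The next lemma, and the one-dimensional case of Lemma 4.4, adapt arguments from [ShV, §2].

**Lemma 4.3.** *Let Λ be Zariski dense. Let H ⊃ G_β be ℚ-simple of real rank at least 2, with U ∩ H full. Suppose that some a ∈ Λ ∩ M ∩ H has no root of unity as an eigenvalue on 𝔤₁. Then U is full.*

*Proof.* Let γ ∈ Λ ∩ Ω and u = u(γ). The group U ∩ H contains Z, so it is normal in U. Also uZ⁻u⁻¹ = γZγ⁻¹ is full. By (F1), uHu⁻¹ is full. So uaˡu⁻¹a⁻ˡ ∈ Λ for some l, and the image of u in 𝔤₁ lies in 𝔳₁. These images span 𝔤₁. ∎

Let Hyp denote the hyperbolic plane.

**Lemma 4.4.** *Suppose G_β is isogenous to R_{F/ℚ}Spin(Hyp ⊥ J), where F ⊂ K and J = 𝔤₂ is an anisotropic quadratic space over F. Let W ⊂ J be an F-subspace such that G_W = R_{F/ℚ}Spin(Hyp ⊥ W) has real rank at least 2. If dim W = 1, assume that F is not a CM field. If Λ is Zariski dense and W is available, then Z is full.*

*Proof.* Write x^±(v), v ∈ J, for the elements of Z and Z⁻. Suppose W ≠ J. For γ = unu′ ∈ Λ, both x⁺(W) and nx⁺(W)n⁻¹ are full for u⁻¹Λu. Conjugation by U does not affect availability in J, and M has a dense orbit on J. So we may assume that x⁻(Fy) is full for some y ∉ W ∪ W^⊥. By induction, it suffices to show that W + Fy is available.

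*Case dim W ≥ 2.* Scale y so that x⁻(y) ∈ Λ. Write x⁻(y) = zw′z with z ∈ Z(ℚ), and conjugate Λ so that w′z² ∈ Λ. The element w′ interchanges x^±(W) and x^∓(s_yW), where s_y is the reflection in y. So x⁻(s_yW) is full. Since W ∩ s_yW ⊃ W ∩ y^⊥ ≠ 0, (F1) shows that G_W is full. Conjugating x⁻(W) back shows that s_yW is available. Finally, W + s_yW = W + Fy.

*Case dim W = 1.* The group G_{W+Fy} is R_{E/ℚ}SL₂ for a quadratic extension E/F. Let e^± denote its elementary matrices. The groups e⁺(F) and e⁻(Fx) are full, where x ∈ E∖F and tr x ≠ 0. Scale x so that e⁻(O_F x) ⊂ Λ.

Let θ ≠ 1 be a unit of F congruent to 1 modulo a sufficiently divisible integer, and put s = (θ−1)/tr x. Then

γ_θ = e⁻(−x/θ) e⁺(s) e⁻(x) ∈ Λ.

Its first column is (1 + sx, s·Nm(x)/θ), whose second entry lies in F. Hence

γ_θ e⁺(F) γ_θ⁻¹ = e⁺(z_θ)e⁻(F)e⁺(−z_θ), where z_θ ∈ θx/Nm(x) + F.

By Theorem A, the conjugate of R_{F/ℚ}SL₂ by e⁺(z_θ) is full. Take two such units θ ≠ θ′, and compare the two conjugates of diag(ε, ε⁻¹). This gives

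e⁺((1−ε²)(z_θ − z_θ′)) ∈ Λ

for all ε in a finite-index subgroup of O_F^×. Since F is not CM, Dirichlet's unit theorem shows that the elements 1−ε² span F over ℚ. As z_θ − z_θ′ ∉ F, the group e⁺(E) is full. ∎

## 5. ℚ-rank one, with G_β of higher real rank

By Tits' classification over number fields [Ti] (see also [CLM]), one of the following holds.

- **(I)** 𝒢 = SU(V, h), with h skew-Hermitian over an algebra D of degree d ≥ 3 with an involution of the second kind. The centre K′ of D is a quadratic étale K-algebra. The case K′ = K × K gives SL₂ over a division algebra.
- **(II)** G_β is isogenous to R_{K/ℚ}Spin(Hyp ⊥ J), where dim_K J = 1 or dim_K J ≥ 3.

In (II), the G_β-module 𝔤₁ ⊕ 𝔤₋₁ is a sum of spin or half-spin modules, because λ has only the weights ±1 on it.

In this section we choose g = un by Lemma 4.2, and a torus T ⊂ M ∩ G_β normalized by n. We then choose a by Lemma 4.1. By Lemma 4.2(a) and Lemma 4.3 with H = G_β, it suffices to prove that Z is full.

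### 5.1. Case (I)

Let ξ, η be a hyperbolic pair defining λ. For e ∈ D of reduced norm 1, let m(e) be given by ξ ↦ ξe and η ↦ ηē⁻¹, acting trivially on the orthogonal complement. The space 𝔤₂ consists of the Hermitian elements s ∈ D, and m(e) acts on it by s ↦ esē.

Write nη = ξc, and put ι(e) = cēc⁻¹. Then n m(e) n⁻¹ = m(ι(e)⁻¹). The element t = c c̄⁻¹ satisfies ι(t) = t⁻¹. For generic c, the algebra E = K′[t] is maximal étale in D, and E = E₀ ⊗_K K′ with E₀ = E^ι. So n normalizes the torus

T = {m(e) : e ∈ E, N_{E/K′}(e) = 1}.

As a Galois module, X*(T) ⊗ ℚ = Y ⊕ Y′, where

Y = Ind_K^ℚ(ρ) and Y′ = Ind_K^ℚ(ρ ⊗ χ).

Here ρ is the (d−1)-dimensional part of the permutation representation of E₀/K, and χ is the character of K′/K.

Take three large primes that split completely in K′. At a place v of K above one of them, E₀ ⊗ K_v is generated by a component of t in GL_d(O_v). Multiplying n by m(e) moves this component through a whole coset of SL_d(O_v). So Lemma 4.2(c) lets us prescribe the Frobenius cycle types.

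At one place above each of the three primes, prescribe respectively a transposition, a (d−1)-cycle and a d-cycle. At all other places above them, prescribe the identity. The Galois group then contains an independent copy of S_d for each embedding of K, acting trivially on the normal closure of K′. Hence Y and Y′ are irreducible and nontrivial.

Complex conjugation has a nonzero fixed vector in Y, because d ≥ 3. The same holds for Y′ unless K is totally real, K′ is CM, and E₀ is totally real. When K is totally real and K′ is CM, use Lemma 4.2(d) to give t an eigenvalue off the unit circle at one place. This is possible because c can be multiplied by any element of SL_d(ℂ), and it suffices to give c an antidiagonal 2×2 block with entries of different absolute values. Then E₀ is not totally real.

So T is ℚ-anisotropic and has no nontrivial ℚ-quotient that is compact over ℝ. By Dirichlet's theorem for tori, T ∩ Γ is Zariski dense in T.

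Over ℂ, each embedding of K contributes a maximal torus of SL_d × SL_d to T, and a summand ℂᵈ ⊗ ℂᵈ to 𝔤₂. The weights on 𝔤₂ are thus distinct and nonzero. The weights on 𝔤₁ are nonzero and involve only one SL_d, so they differ from those on 𝔤₂. Require u₂ to have a nonzero component in every weight space. Then Z is full by Lemma 4.1.

### 5.2. Case (II), using units of K

Suppose that K has infinitely many units, and that either K is not CM or dim J = 1. Put F = K if K is not CM. Otherwise let F be the maximal real subfield, and regard J = K as a binary quadratic space over F.

Let T be the identity component of the Zariski closure of λ(O_F^×). Its weights on 𝔤₁ and 𝔤₂ are τ and τ² respectively, for the embeddings τ of F. The weights τ² are distinct because F is not CM. They differ from the weights on 𝔤₁, because a unit of infinite order is not Galois conjugate to its square.

Require u₂ ≠ 0. Then Fu₂ is available by Lemma 4.1, and Lemma 4.4 applies.

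### 5.3. Case (II), remaining fields

We are left with K = ℚ or K a CM field, and dim J ≥ 3. If K = ℚ, then J is indefinite, since G_β has real rank at least 2. By the Hasse–Minkowski theorem, dim J is 3 or 4.

Write n = wm. The group M acts on J by proper similitudes, and w acts on SO(J) as a reflection s₀ does. So n acts on SO(J) by conjugation by the similitude s = s₀∘Ad(m). Let μ be its multiplier, and require (s² − μ)u₂ ≠ 0.

The rotation s²/μ has a nonzero fixed vector: either dim J is odd, or s is improper. Hence W = (s² − μ)J is an s-stable plane, and u₂ ∉ W^⊥. Let T be the image of R_{K/ℚ}Spin(W). We arrange that T ∩ Γ is Zariski dense, as follows.

*If K = ℚ,* use Lemma 4.2(d) to make W indefinite. This is possible on every component. Multiplying s by a large generic hyperbolic rotation produces a real eigenvalue of absolute value greater than |μ|^{1/2}, and its eigenvector is isotropic and lies in W_ℝ.

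*If K is CM,* choose a large prime that splits completely in K. Use Lemma 4.2(c) to make W anisotropic at exactly one place above it. Both types of plane can be prescribed, because the rotations of a unimodular plane of either type take all unit spinor norms. Frobenius now changes the sign of exactly one of the basic characters of T. So T is ℚ-simple and anisotropic, and T(ℝ) is noncompact.

The weights of T are ±χ_τ on 𝔤₁ and ±2χ_τ on W, where the χ_τ are independent. So W is available by Lemma 4.1, and Lemma 4.4 applies.

## 6. ℚ-rank one, with G_β of real rank one

We are now in case (II), K is ℚ or imaginary quadratic, and 𝔤₁ ≠ 0. Let C be the identity component of the centralizer of G_β. Let C₁ be the identity component of the Zariski closure of C ∩ Γ.

### 6.1. Distinct weights

Suppose that a maximal torus of C₁ has distinct nonzero weights on 𝔤₁. Choose an element of C₁ ∩ Γ none of whose eigenvalues on 𝔤₁, and none of whose eigenvalue ratios, is a root of unity. This is a Zariski-open condition, since only roots of unity of bounded degree can occur. Let T be the identity component of the Zariski closure of the group it generates.

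Take g = xy. Here x ∈ Γ ∩ exp 𝔤₁ has a nonzero component in every weight space, and 1 ≠ y ∈ Γ ∩ Z⁻. Since y centralizes T, Lemma 4.1 shows that U is full.

We now determine from Tits' tables which groups remain.

*Suppose dim_K J = 1.* The weights of a maximal torus of C on 𝔤₁ are restrictions of absolute roots of level one, and they are distinct and nonzero. Also C(ℝ) is noncompact. The possible types are as follows.

- For triality D₄ and for E₆, the group C is ℚ-simple. So C₁ = C by Borel density.
- For type D_m with m ≥ 4 and K ≠ ℚ, the group C is semisimple without compact factors. So C₁ = C.
- For SU_m over a quadratic extension of K ≠ ℚ, the group C₁ contains the derived group of C and a nontrivial central torus. This separates the weights if m ≥ 4. If m = 3, either C₁ = C or dim C₁ = 1.
- For SU_m over a quadratic extension K′ of ℚ, Meyer's theorem and the rank assumptions leave two cases. Either m = 3 and K′ is real, so that C₁ = C, or m = 4, which is type D₃.
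- Type D_m with m ≥ 3 and K = ℚ is treated in §7.

*Suppose dim_K J ≥ 3.* Then K = ℚ and J is definite. The orthogonal groups and the groups of types C and F₄ then have real rank one (for type C, by Meyer's theorem). What remains are outer forms, with respect to a real quadratic field, with real group SL_m(ℍ) or E₆^{−26}.

### 6.2. Real root system of type A

Apart from §7, the remaining real groups are SL_m(𝔻), where either m = 3 and 𝔻 is ℂ or the octonions, or m ≥ 3 and 𝔻 = ℍ. In each case

𝔤₁ ⊗ ℝ = 𝔻^{m−2} ⊕ 𝔻^{m−2},

and the bracket is the product of a row and a column, with values in 𝔤₂ ⊗ ℝ = 𝔻.

The centre of C contains a one-dimensional ℚ-torus T₀, anisotropic over ℚ and split over ℝ. It acts on the two summands by opposite characters. The group G_β is isogenous to Spin(Hyp ⊥ J) over ℚ, with J definite of dimension r = dim 𝔻. (For 𝔻 = ℂ, take J = K with its norm form.) The even Clifford algebra Cl⁰(J_ℝ) acts irreducibly on each coordinate 𝔻 of 𝔤₁ ⊗ ℝ.

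If m = 3, put T = T₀. If m ≥ 4, choose an element of Γ in the factor SL_{m−2}(ℍ) of C such that no ratio of its 2m−4 eigenvalues is a root of unity. Let T be generated by T₀ and the torus determined by this element. In either case a generic X₁ ∈ 𝔤₁ generates 𝔤₁ under T and Cl⁰(J).

Let j span Lie T₀, and put X = [X₁, [j, X₁]], which is nonzero for generic X₁. Let N be the Heisenberg group with Lie algebra spanned by X₁, [j, X₁] and X. Conjugation by M(ℝ) takes this algebra to the real span of E₁₂, E₂ₘ, E₁ₘ. So N and the 𝔰𝔩₂-triple of X generate a ℚ-group H with real Lie algebra 𝔰𝔩₃(ℝ), and H ∩ U = N.

Write 𝔤₂ = ξ ∧ J with ξ isotropic, and X = ξ ∧ e. Choose c ∈ Γ ∩ Spin(e^⊥) such that the vectors ξᵢ = c⁻ⁱξ, 0 ≤ i ≤ r, form a basis of e^⊥. This holds for generic c. Scale X₁ so that x = exp X₁ ∈ Γ, and put g = xc. By Lemma 4.1, 𝔳 is T-stable and N is full.

Say that sNs⁻¹ is *based at i* if s ∈ G_β(ℚ), sξ ∈ ℚξᵢ and se = ±e. For l ≠ i, such a group and exp(ℚξ_l ∧ e) generate a conjugate of H. By (F1), this conjugate is full whenever both generating groups are.

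We claim that every ξᵢ ∧ e is available. For i = 1, use g⁻¹Ng = c⁻¹Nc. Suppose ξᵢ ∧ e is available. Together with N it generates a full group Hᵢ containing x. Then g⁻¹Hᵢg = c⁻¹Hᵢc is full, and its Lie algebra contains ξᵢ₊₁ ∧ e. This proves the claim.

Let w_{il} ∈ Spin⟨ξᵢ, ξ_l, e⟩(ℚ) interchange the lines ℚξᵢ and ℚξ_l and send e to −e. By the last two paragraphs, w_{il} carries full groups based at i to full groups based at l. So for 2 ≤ i ≤ r, the element

sᵢ = w_{i0} w_{1i} w_{01} ∈ P

carries full groups based at 0 to full groups based at 0.

Let vᵢ span the image of ⟨ξ₀, ξ₁, ξᵢ⟩ ∩ ξ^⊥ in J = ξ^⊥/ξ. On J, the element sᵢ is a rotation of the plane ⟨e, vᵢ⟩ that sends e to −e. So it acts on 𝔤₁ as a scalar multiple of evᵢ ∈ Cl⁰(J). Since e, v₂, …, v_r is a basis of J, these elements generate Cl⁰(J). Hence 𝔳₁ ⊃ Cl⁰(J)X₁. As 𝔳₁ is T-stable, it equals 𝔤₁.

## 7. Quaternionic skew-Hermitian groups over ℚ

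In the last case, G is isogenous to SU(V, h), and we work in that group. Here h is skew-Hermitian over a quaternion division algebra D over ℚ, and

V = ξD ⊕ V₀ ⊕ ηD, h(ξ, η) = 1, dim_D V = m ≥ 3.

For v, v′ ∈ V₀ and z ∈ ℚ, the elements of U and U⁻ are

u⁺(v,z): ξ ↦ ξ, v′ ↦ v′ + ξh(v,v′), η ↦ η + v + ξ(z + ½h(v,v)),

u⁻(v,z): η ↦ η, v′ ↦ v′ − ηh(v,v′), ξ ↦ ξ + v + η(z − ½h(v,v)).

We identify 𝔤₁ with V₀. On V₀, the element n(u⁻(v,z)) acts by

v′ ↦ v′ + v(z − ½h(v,v))⁻¹h(v,v′).

In particular, if i = h(x,x) and t ∈ D^×, then n(u⁻(xt,z)) fixes x^⊥ ∩ V₀ pointwise and sends

x ↦ x(2z + Nm(t)i)(2z − Nm(t)i)⁻¹.  (7.1)

If m = 3, the rank assumption forces D to be indefinite. If m = 4 and G is of inner type, C has three factors of type A₁, at least one of them noncompact. By triality we may then take D indefinite. So when D is definite, we may assume that C₀ = SU(V₀) is ℚ-simple. Its real group SO*(2m−4) is noncompact.

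### 7.1. D definite

Choose 0 ≠ X ∈ 𝔤₁ with exp X′ ∈ Γ, and put v = exp X. Then exp X′ = vw_Xv. Conjugate Γ so that v²w_X ∈ Γ. By (7.1), w_X acts on V₀ as the involution r ∈ C₀(ℚ) that is −1 on XD and 1 on its complement.

Choose b ∈ C₀ ∩ Γ so that t = rb has the following properties:

1. t² ∈ Γ;
2. no eigenvalue of t on ℂ^{2m−4}, and no ratio of two eigenvalues, is a root of unity;
3. t and rtr generate the algebra End_D(V₀).

Property (1) holds for b in a finite-index subgroup. Properties (2) and (3) hold on nonempty Zariski-open sets. For (3), note that in an eigenbasis of a generic t all matrix entries of r are nonzero, so t and rtr have no common invariant subspace.

Put g = v²w_Xb, and let T be the identity component of the Zariski closure of ⟨t²⟩. The element w_Xb centralizes T. By Lemma 4.1, ℚ[t]X ⊂ 𝔳 and ℚ[aˡ] = ℚ[t] for every l ≥ 1. Now

Ad(w_Xb)X′ = −rbrX = tX ∈ 𝔳.

Since v ∈ U_Λ, we get Ad(g)X′ ∈ 𝔳. So X′ is available, say γ = exp(lX′) ∈ Λ. We have u(γ) = exp(X/l) ∈ U_Λ, so (F2) shows that 𝔳₁ is stable under rℚ[t]r. It is also stable under ℚ[t]. By (3), 𝔳₁ = V₀.

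### 7.2. D indefinite

Choose g = un by Lemma 4.2, with u = u⁺(x, ∗), x ≠ 0, and nη = ξc. Use (d) to make E = ℚ(c) = ℚ(√Δ) real quadratic, with Δ ∈ ℤ. Write

i = h(x,x) = i₀ + i₁, with i₀ ∈ E and i₁ ∈ E^⊥,

so that i₁e = ēi₁ for e ∈ E. Use (b) to make i₀ and i₁ nonzero.

Let T be the norm-one torus of E, acting by ξ ↦ ξe and η ↦ ηe, and trivially on V₀. It commutes with n and acts on 𝔤₁ by right multiplication. Since i₀ ≠ 0, the bracket is nonzero on xE. So Lemma 4.1 shows that

N = {u⁺(xs, z) : s ∈ E, z ∈ ℚ}

is full. In particular Λ is Zariski dense.

Let H = SU(ξD ⊕ xD ⊕ ηD). It is simple of type D₃ and has real rank at least 2. By Lemma 4.3 it suffices to show that U ∩ H is full. Since N and U ∩ H are normal in U, we may conjugate Λ and Γ by U(ℚ) while proving this.

For κ ∈ ℚ(i) of norm one, put

N⁻_κ = {u⁻(xκs, z) : s ∈ E, z ∈ ℚ}.

Suppose that γ ∈ Λ ∩ H ∩ Ω, that the η-coordinate of γξ lies in E, and that n(γ)x = xκ. Then n(γ)Nn(γ)⁻¹ = N⁻_κ, so N⁻_κ is full for u(γ)⁻¹Λu(γ). The group Z⁻ = g⁻¹Zg is full. Taking γ ∈ Z⁻, we may therefore assume that N⁻₁ is full.

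**Step 1: we can make N⁻_κ full for some κ ∉ ℚ.** Choose ℓ ≥ 1 such that u^±(xt, z) ∈ Λ for all t ∈ ℓℤ[√Δ] and z ∈ ℓℤ. For a norm-one unit θ = θ₀ + θ₁√Δ of ℤ[√Δ], put

γ = u⁻(−xtθ, z) · u⁺(0, ℓ) · u⁻(xt, z) ∈ Λ.

Set e = z − ½Nm(t)i₀, c₁ = e − ½i₁t² and c₂ = e − ½i₁t²θ². The η-coordinate of γξ is

c₁ + c₂ + θ̄t̄ i t + ℓc₂c₁.

Its E^⊥-component is

−½ i₁t²θ · (tr θ − 2 + ℓ·tr(θe)).

Write i₀ = q√Δ. This component vanishes exactly when

θ₀z = A·Nm(t) + B, where A = qθ₁Δ/2 and B = (1−θ₀)/ℓ.  (7.2)

Take θ ≠ 1 congruent to 1 modulo a sufficiently divisible integer. Then A, B ∈ ℓℤ, and θ₀ is prime to 2ℓΔAB. The norm is surjective on units modulo θ₀. So there is t₀ ∈ ℓℤ[√Δ] with A·Nm(t₀) + B ≡ 0 (mod θ₀). For each t = t₀ + ℓθ₀R with R ∈ ℕ, equation (7.2) then has a solution z ∈ ℓℤ.

Let R → ∞. Then z/Nm(t) → ϱ = A/θ₀. The two outer factors of γ are λ-dilates of families that converge in Ω(ℝ), so their coordinates u(·) and u′(·) tend to 1. The element n⁻(u⁺(0,ℓ)) acts trivially on V₀. So γ ∈ Ω for large R, and (4.1) and (7.1) give n(γ)x = xκ with

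κ → (2ϱ + i)²(2ϱ − i)⁻².

This limit equals ±1 for only finitely many ϱ, and ϱ takes infinitely many values as θ varies. So we can arrange κ ≠ ±1. Since κ has norm one, κ ∉ ℚ.

**Step 2: U ∩ H is full.** Let Λ₀ be generated by Λ ∩ N and Λ ∩ N⁻_κ. Some b ∈ T ∩ Γ of infinite order normalizes both of these groups. Put Λ₁ = ⟨Λ₀, b⟩.

Since κ ∉ ℚ, there are rational s ≠ 0 and z with

c′ = z − ½s²i ∈ ℚκ.

After rescaling (s, z) to (Rs, R²z), the element y = u⁻(xκs, z) lies in Λ₀. We have yξ = ξ + xκs + ηc′, so

u(y) = u⁺(xκs c′⁻¹, ∗) ∈ N.

Apply (F2) to Λ₁, b and y. The space 𝔳₁ of Λ₁ is then stable under right multiplication by κ⁻¹Eκ, as well as by E. Since i₀ and i₁ are nonzero, κ lies in neither E nor E^⊥. So these two fields are distinct, and they generate D. Hence U ∩ H is full for Λ₁.

Finally, Λ₀ is normal in Λ₁ with cyclic quotient. So it contains the commutators of b with Λ₁ ∩ U. Their images span xD, because b − 1 is invertible on xD. Thus U ∩ H is full for Λ₀, and hence for Λ.

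This completes the last case and the proof of the Theorem. ∎
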